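\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumerate}
\usepackage[centering]{geometry}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\hdim}{\dim_H}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Jarn\'ik--Besicovitch theorem for affine subspaces]{A Jarn\'ik--Besicovitch theorem for arbitrary affine subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

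\begin{abstract}
The Hausdorff dimension of the set of simultaneously $\tau$-approximable points on an affine subspace of $\R^n$ depends on the arithmetic of the subspace. Huang [Geom. Funct. Anal. 2024] showed that it takes its generic value when $\tau\omega<1$, where $\omega$ is the Diophantine exponent of the parametrizing matrix. In this paper, we give a dimension formula with no Diophantine hypothesis. It holds for every line and every $\tau>0$. On a subspace of dimension $d\ge2$, it holds whenever the Hausdorff dimension exceeds
\[
\min\{d-1,\ d/(1+\tau)\},
\]
and we show that this threshold is sharp. Closed formulae follow for hyperplanes and for all subspaces defined over the algebraic numbers. The lower bound comes from applying a radial projection theorem to a fractal subgroup of $\R^{d+1}$.
\end{abstract}

\maketitle

\section{Introduction}

A basic task of metric Diophantine approximation is to measure the set of points that have unusually good rational approximations. For $\tau>0$, let
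\[
\cS_n(\tau):=\{y\in\R^n:\|qy\|<q^{-\tau}\text{ for infinitely many }q\in\N\},
\]
where $\|\cdot\|$ is the distance to the nearest integer vector in the supremum norm $|\cdot|$. The {\it simultaneous exponent} of $y$ is $\sigma(y):=\sup\{\tau:y\in\cS_n(\tau)\}$. It is always at least $1/n$, with equality almost everywhere. The size of the exceptional sets is classical.

\begin{thm}[Jarn\'ik, Besicovitch]
For $\tau\ge1/n$, we have $\hdim\cS_n(\tau)=(n+1)/(1+\tau)$.
\end{thm}

The corresponding problem on a submanifold of $\R^n$ has been studied intensively. For curved manifolds see, for example, \cite{BS,BDV,BY}. We are concerned with the flat case. After a permutation of the coordinates, an affine subspace of dimension $d\ge1$ and codimension $m=n-d\ge1$ can be written as
\[
\cL_A:=\{(x,\tilde xA):x\in\R^d\},\qquad \tilde x:=(1,x),
\]
where $A$ is a real $(d+1)\times m$ matrix and vectors are rows. Let $\omega(A)$ be the supremum of those $w$ for which $\|Ak^{\mathrm T}\|<|k|^{-w}$ has infinitely many solutions $k\in\Z^m$. The exponents of almost every point of $\cL_A$ were studied by Kleinbock \cite{Kl} and Zhang \cite{Zh}. On Hausdorff dimension, Beresnevich, Lee, Vaughan and Velani proved a lower bound, and Huang, improving on his work with Liu \cite{HL}, found a range where the exact value is the generic one.

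\begin{thm}[{\cite{BLVV} and \cite[Theorems 2.5 and 2.6]{Hu}}]\label{t:known}
If $1/n\le\tau<1/m$, then
\[
\hdim(\cS_n(\tau)\cap\cL_A)\ge\frac{d+1-m\tau}{1+\tau}.
\]
If $1/n\le\tau<1/\omega(A)$, then the two sides are equal.
\end{thm}

Huang points out after \cite[Theorem 2.5]{Hu} that it is unclear what happens outside his range. To our knowledge, the dimension for $\tau\omega(A)>1$ has been found only in special situations, such as rational subspaces, or coordinate subspaces, where the question reduces to the theorem of Borosh and Fraenkel \cite{BF} on restricted denominators.

We study, for an arbitrary matrix $A$ and an arbitrary $\tau>0$, the set
\[
E(A,\tau):=\{x\in\R^d:\sigma(x,\tilde xA)\ge\tau\}.
\]
The rational points near $\cL_A$ are recorded by the {\it Bohr sets} and their cardinalities,
\[
\cB(R,\delta):=\{v\in\Z^{d+1}:|v|\le R,\ \|vA\|\le\delta\},\qquad N(R,\delta):=\#\cB(R,\delta).
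\]
We write $\cB_A$ and $N_A$ when the matrix varies. For $0<\eps<1$, put
\[
\cQ(\eps):=\big\{Q>1:N(Q^{1+\eps},Q^{\eps-\tau})\ge Q^{(d+1/2)\eps}N(Q,Q^{\eps-\tau})\big\}.
\]
The pre-dimensional number at the scale $Q$ is
\begin{equation}\label{eq:sQ}
s_Q(\eps):=\begin{cases}
\displaystyle\inf_{Q^{-\tau}\le R\le Q^{1-\eps}}\frac{\log N(Q,Q^{-\tau})-\log N(R,Q^{-\tau})}{\log Q-\log R}&\text{if }Q\in\cQ(\eps),\\[2ex]
0&\text{if }Q\notin\cQ(\eps),
\end{cases}
\end{equation}
and we set
\[
s^*:=\inf_{0<\eps<1}\ \limsup_{Q\to\infty}s_Q(\eps),\qquad \Delta:=\min\Big\{d-1,\frac d{1+\tau}\Big\}.
\]
The number $\Delta$ is the dimension of the set of $\tau$-approximable points in $\R^{d-1}$, and it vanishes for lines. We use the convention $\hdim\emptyset=0$.

\begin{thm}\label{t:main}
For every $A$, every $\tau>0$ and every non-empty open set $U\subset\R^d$,
\[
\min\{d,s^*\}\le\hdim(E(A,\tau)\cap U)\le\max\big\{\min\{d,s^*\},\Delta\big\}.
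\]
In particular, the formula
\begin{equation}\label{eq:formula}
\hdim E(A,\tau)=\min\{d,s^*\}
\end{equation}
holds for every line in $\R^n$, and it holds for every affine subspace as soon as one of its two sides exceeds $\Delta$.
\end{thm}

In a wide range, $s^*$ is governed by the single exponent
\[
\nu:=\limsup_{Q\to\infty}\frac{\log N(Q,Q^{-\tau})}{\log Q}.
\]

\begin{thm}\label{t:count}
If $\nu>d$, then
\[
\hdim E(A,\tau)=\min\Big\{d,\frac{\nu}{1+\tau}\Big\}.
\]
The hypothesis is satisfied by every affine subspace when $\tau<1/m$.
\end{thm}

We evaluate the dimension for two families of subspaces.

\begin{cor}\label{c:hyper}
Let $\cL_A$ be a hyperplane and let $\omega=\omega(A)\in[1/n,\infty]$. For $0<\tau<\max\{1,\omega\}$,
\[
\hdim E(A,\tau)=\min\bigg\{n-1,\ \max\Big\{\frac{n-\tau}{1+\tau},\ \frac n{1+\tau}-\frac1{1+\omega}\Big\}\bigg\}.
\]
\end{cor}

The second term of the maximum takes over at $\tau=1/\omega$, the endpoint of Huang's range.

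For the second family, let $\widehat\cL_A:=\{(v,vA):v\in\R^{d+1}\}$. For a rational linear subspace $V\subset\R^{n+1}$, put
\[
\phi(V):=(1+\tau)\dim(V\cap\widehat\cL_A)-\tau\dim V.
\]

\begin{cor}\label{c:alg}
Suppose that the entries of $A$ are algebraic, and let $\tau>0$. Among the rational subspaces maximizing $\phi$ there is a unique one, $V_\tau$, of largest dimension. Let $\cL_\tau:=\{y\in\cL_A:(1,y)\in V_\tau\}$. If $\cL_\tau$ is empty, then so is $E(A,\tau)$. Otherwise
\[
\hdim E(A,\tau)=\min\Big\{\dim\cL_\tau,\ \frac{\phi(V_\tau)}{1+\tau}\Big\}.
\]
\end{cor}

When $d\ge2$ and $s^*<\Delta$, Theorem \ref{t:main} gives only bounds. The next result shows that both bounds are attained, and that the growth exponents of $N$ no longer determine the dimension.

\begin{thm}\label{t:sharp}
Let $d\ge2$, $\tau>0$ and $m>4(d+1)/\tau$. There are real $(d+1)\times m$ matrices $A$ and $A'$ such that, for $R\ge1\ge\delta$,
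\begin{equation}\label{eq:sameN}
\log N_A(R,\delta)-\log N_{A'}(R,\delta)=o(\log(R/\delta))\quad\text{as }R/\delta\to\infty,
\end{equation}
while $\hdim E(A,\tau)=\Delta$ and $E(\gamma A',\tau)=\emptyset$ for every $\gamma\in\mathrm{GL}_{d+1}(\Z)$.
\end{thm}

The matrices $\gamma$ are included to show that the approximable points have not merely been moved to infinity.

\begin{rem}
For $\tau'>\tau$, the set of $x$ with $(x,\tilde xA)\in\cS_n(\tau)$ lies between $E(A,\tau')$ and $E(A,\tau)$. Hence $\cS_n(\tau)\cap\cL_A$ and $E(A,\tau)$ have the same dimension, except possibly at the countably many jumps of the monotone function $\tau\mapsto\hdim E(A,\tau)$. Since $\nu$ is continuous in $\tau$ by Lemma \ref{l:cover}, Theorem \ref{t:count} and Corollary \ref{c:hyper} hold unchanged for $\cS_n(\tau)\cap\cL_A$.
\end{rem}

\begin{rem}
Definition \eqref{eq:sQ} reflects two ways of improving the natural cover. If $Q\notin\cQ(\eps)$, the relevant rational points of height about $Q$ are close to one hyperplane of $\cL_A$. If $Q\in\cQ(\eps)$, they may still form clusters of diameter $R/Q$, and the number of clusters is at most about $N(Q,Q^{-\tau})/N(R,Q^{-\tau})$.

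To prove that nothing more can be saved, we do not estimate the spacing of the rational points. We work in $\R^{d+1}$, where Bohr sets have additive structure, and construct a subgroup of the kind introduced by Erd\H os and Volkmann \cite{EV}, all of whose directions are well approximable. Its dimension is obtained from measures that each involve only one scale, as in the theory of sets with large intersections \cite{Fa,He,PR}. The radial projection theorem of Orponen, Shmerkin and Wang \cite{OSW} then shows that passing to directions loses no dimension. In the opposite sense, Jarn\'ik's theorem has long supplied examples in projection theory, see \cite{KM}.
\end{rem}

Section \ref{s:pre} collects the tools. The two bounds of Theorem \ref{t:main} are proved in Sections \ref{s:upper} and \ref{s:lower}, and Theorem \ref{t:count} is obtained along the way. The corollaries are proved in Section \ref{s:cor}, and Theorem \ref{t:sharp} in Section \ref{s:sharp}.

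\section{Preliminaries}\label{s:pre}

We put $D:=d+1$. Constants implied by $\ll$, $\gg$, $\asymp$ and $O(\cdot)$ may depend on the parameters that have been fixed, but never on the scales $Q$, $R$, $\delta$. Unless otherwise stated, balls $B(z,r)$ and diameters refer to the supremum norm. We write $\cH^s$ and $\cH^s_\infty$ for Hausdorff measure and Hausdorff content.

\subsection{Bohr sets and lattice points}

The three lemmas of this subsection are standard.

\begin{lem}\label{l:cover}
For $R,\delta>0$, $T_1,T_2\ge1$ and $y\in\R^D$,
\[
\#\{v\in\Z^D:|v-y|\le T_1R,\ \|vA\|\le T_2\delta\}\le(3T_1)^D(3T_2)^mN(R,\delta).
\]
In particular, $N(R,\delta)\gg R^D\delta^m$ if $\delta\le1$.
\end{lem}

\begin{proof}
For each $v$ counted on the left, choose $p\in\Z^m$ with $|vA-p|\le T_2\delta$. Divide the range of $v$ into at most $(3T_1)^D$ cubes of side at most $R$, and the range of $vA-p$ into at most $(3T_2)^m$ cubes of side at most $\delta$. Two vectors belonging to the same pair of cubes differ by an element of $\cB(R,\delta)$. For the last assertion, take $y=0$, $T_1=1$ and $T_2=1/\delta$.
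\end{proof}

\begin{lem}\label{l:minima}
Let $\lambda_1\le\dots\le\lambda_k$ be the successive minima of a symmetric convex body $K\subset\R^k$ with respect to a lattice $\Lambda$. Then, with constants depending only on $k$,
\[
\#(K\cap\Lambda)\asymp\prod_{i=1}^k\max\{1,\lambda_i^{-1}\}.
\]
If $K\cap\Lambda$ spans $\R^k$, then $\#(K\cap\Lambda)\asymp\operatorname{vol}(K)/\det\Lambda$.
\end{lem}

\begin{proof}
The upper bound is in \cite{Henk}. For the lower bound, take independent vectors $u_i\in\lambda_iK\cap\Lambda$ and count the sums $\sum c_iu_i$ with $|c_i|\le1/(k\lambda_i)$. The last assertion follows by Minkowski's second theorem.
\end{proof}

Let $\lambda_i(R,\delta)$ be the successive minima of $\{(v,p):|v|\le R,\ |vA-p|\le\delta\}$ with respect to $\Z^D\times\Z^m$. Lemma \ref{l:minima} gives
\begin{equation}\label{eq:minima}
N(R,\delta)\asymp\prod_{i=1}^{n+1}\max\{1,\lambda_i(R,\delta)^{-1}\}\qquad(\delta\le1).
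\end{equation}

\begin{lem}\label{l:linalg}
\begin{enumerate}[\upshape(1)]
\item Let $X\subset\R^D$ be finite. If $|\det(v_0,\dots,v_d)|<R^D$ for all $v_0,\dots,v_d\in X$, then $X$ lies within distance $R$ of a linear hyperplane.
\item If $|v_i|\le Q^{1+\eps}$ for all $i$ and $|\det(v_0,\dots,v_d)|\ge Q^D$, then
\[
|c|\le D!\,Q^{d\eps-1}|c_0v_0+\dots+c_dv_d|\quad\text{for all }c\in\R^D.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $v_0,\dots,v_d\in X$ in turn so that the Euclidean distance $h_i$ from $v_i$ to the span of its predecessors is maximal. Then $h_0\ge\dots\ge h_d$ and $h_0\cdots h_d<R^D$. Thus $X$ lies within distance $h_d<R$ of the span of $v_0,\dots,v_{d-1}$.

(2) This is Cramer's rule.
\end{proof}

\subsection{Projections and slices}

For a subset $Z$ of a Euclidean space, let $\PP(Z)$ be the set of lines $\R z$ with $z\in Z\setminus\{0\}$, regarded as a subset of projective space. The following theorem is the deep input of the lower bound.

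\begin{thm}[{\cite[Theorem 1.1]{OSW}}]\label{t:OSW}
Let $X,Y\subset\R^2$ be Borel sets, and suppose that $X$ is not contained in a line. Then
\[
\sup_{x\in X}\hdim\PP(Y-x)\ge\min\{\hdim X,\hdim Y,1\}.
\]
\end{thm}

We also need four classical facts, due to Marstrand, Mattila, Besicovitch and Eilenberg.

\begin{prop}[{\cite[Chapters 7--10]{Ma}}]\label{p:classical}
Let $K\subset\R^l$ be compact.
\begin{enumerate}[\upshape(1)]
\item For almost every linear subspace $V$ of a given dimension, the orthogonal projection of $K$ to $V$ has dimension $\min\{\hdim K,\dim V\}$.
\item If $0<t<\hdim K$, then $K$ has a compact subset of positive and finite $\cH^t$-measure.
\item If $l\ge3$, $l-2<t<l$ and $0<\cH^t(K)<\infty$, then for almost every linear $2$-plane $\Pi$, the set of $a\in\Pi^\perp$ with $\hdim(K\cap(\Pi+a))=t-l+2$ has positive Lebesgue measure.
\item Let $Z\subset\R^l$ and $u>0$. If $\hdim(Z\cap\ell)\ge u$ for all $\ell$ in a family of parallel lines of positive measure, then $\hdim Z\ge l-1+u$.
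\end{enumerate}
\end{prop}

\subsection{Basic facts on the pre-dimensional numbers}

Call $Q$ {\it $\eps$-full} if there are
\[
v_0,\dots,v_d\in\cB(Q^{1+\eps},Q^{\eps-\tau})\quad\text{with}\quad|\det(v_0,\dots,v_d)|\ge Q^D.
\]
The next lemma shows that this is the geometric meaning of the set $\cQ(\eps)$.

\begin{lem}\label{l:full}
Let $0<\eps<1$, and let $Q$ be sufficiently large in terms of $\eps$.
\begin{enumerate}[\upshape(1)]
\item If $Q\in\cQ(\eps)$, then $Q$ is $\eps$-full.
\item If $Q$ is $\eta$-full, where $\eta=\eps/(8D(D+2))$, then $Q\in\cQ(\eps)$.
\item If $Q$ is not $\eps$-full, then $\cB(Q^{1+\eps/2},Q^{\eps/2-\tau})$ lies within distance $2Q^{1-\eps/2}$ of a linear hyperplane.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\delta'=Q^{\eps-\tau}$.

(1) If $Q$ is not $\eps$-full, then by Lemma \ref{l:linalg} (1) the set $\cB(Q^{1+\eps},\delta')$ is covered by $O(Q^{d\eps})$ balls of radius $Q$. Lemma \ref{l:cover} gives $N(Q^{1+\eps},\delta')\ll Q^{d\eps}N(Q,\delta')$, so $Q\notin\cQ(\eps)$.

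(2) Let $v_0,\dots,v_d$ be as in the definition of $\eta$-fullness. Consider the vectors $w=\sum c_iv_i$, where each $c_i\in[0,Q^{\eps-2\eta}]$ is a multiple of $\lceil Q^{D\eta}\rceil$. Their number is
\[
\gg Q^{D(\eps-(D+2)\eta)}=Q^{(d+7/8)\eps}.
\]
They satisfy $|w|\le DQ^{1+\eps-\eta}$ and $\|wA\|\le DQ^{-\eta}\delta'$. By Lemma \ref{l:linalg} (2), their mutual distances are $\gg Q^{1+\eta}$. Hence the sets $w+\cB(Q,\delta'/2)$ are disjoint subsets of $\cB(Q^{1+\eps},\delta')$. Since $N(Q,\delta'/2)\gg N(Q,\delta')$, we obtain $Q\in\cQ(\eps)$.

(3) Multiplication by $T=\lfloor Q^{\eps/2}\rfloor$ maps the set in question into $\cB(Q^{1+\eps},\delta')$. So Lemma \ref{l:linalg} (1) applies to it with $R=Q/T$.
\end{proof}

We now compare $s^*$ with $\nu$.

\begin{lem}\label{l:nu}
Let $Q_j\to\infty$ be a sequence with $N(Q_j,Q_j^{-\tau})=Q_j^{\nu+o(1)}$.
\begin{enumerate}[\upshape(1)]
\item Suppose that, for every $\eta\in(0,1)$, all but finitely many $Q_j$ are $\eta$-full. Then $s^*=\nu/(1+\tau)$.
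\item If $\nu>d$, then the hypothesis of {\upshape(1)} is satisfied.
\end{enumerate}
\end{lem}

\begin{proof}
Write $Q=Q_j$ and $\delta=Q^{-\tau}$.

(1) The choice $R=Q^{-\tau}$ in \eqref{eq:sQ} shows that $s^*\le\nu/(1+\tau)$ in all cases. For the converse, let $\delta\le R\le Q$ and put $Q'=(R/\delta)^{1/(1+\tau)}$. Then $\max\{1,R\}\le Q'\le Q$. By the definition of $\nu$, uniformly in $R$,
\[
N(R,\delta)\le N(Q',Q'^{-\tau})\le(R/\delta)^{\nu/(1+\tau)}Q^{o(1)}.
\]
Since $N(Q,\delta)=(Q/\delta)^{\nu/(1+\tau)}Q^{o(1)}$, it follows that
\[
\frac{N(Q,\delta)}{N(R,\delta)}\ge(Q/R)^{\nu/(1+\tau)}Q^{-o(1)}.
\]
Fix $\eps$. By Lemma \ref{l:full} (2), $Q_j\in\cQ(\eps)$ for large $j$. As $Q/R\ge Q^\eps$ in \eqref{eq:sQ}, we get $s_{Q_j}(\eps)\ge\nu/(1+\tau)-o(1)$.

(2) Suppose that infinitely many $Q_j$ are not $\eta$-full, and restrict attention to them. Put $\theta=\eta/2$ and $R=Q^{1-\theta}$. By Lemma \ref{l:full} (3), the set $\cB(Q,\delta)$ is covered by $O(Q^{d\theta})$ balls of radius $R$. Thus, by Lemma \ref{l:cover},
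\[
N(R,\delta)\ge Q^{\nu-d\theta-o(1)}=R^dQ^{\nu-d-o(1)}.
\]
A hyperplane contains at most $(2R+1)^d$ integer vectors of norm at most $R$. Hence $\cB(R,\delta)$ spans $\R^D$, and $\lambda_D(R,\delta)\le1$.

Now put $T=Q^{\theta\tau/(1+\tau)}$ and $Q'=TR=Q^{1-\theta/(1+\tau)}$, so that $T\delta=Q'^{-\tau}$. Since $\lambda_i(TR,T\delta)=\lambda_i(R,\delta)/T$, formula \eqref{eq:minima} gives
\[
N(Q',Q'^{-\tau})\gg T^DN(R,\delta)\ge Q^{\nu-\theta(d-\tau)/(1+\tau)-o(1)}.
\]
The left-hand side is at most $Q'^{\,\nu+o(1)}=Q^{\nu-\theta\nu/(1+\tau)+o(1)}$. Therefore $\nu\le d-\tau$, a contradiction.
\end{proof}

\section{Upper bound of $\hdim E(A,\tau)$}\label{s:upper}

Fix $M\ge1$ and a small number $\xi\in(0,\tau)$. In this section, $Q$ runs over large powers of $2$ and $\delta=Q^{-\tau}$. Let $F_Q$ be the set of $x\in[-M,M]^d$ for which there is a vector $v=(q,p)\in\Z\times\Z^d$ with
\begin{equation}\label{eq:witness}
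Q/2<q\le Q,\qquad|q\tilde x-v|\le Q^\xi\delta,\qquad\|vA\|\le Q^\xi\delta.
\end{equation}
Any such $v$ belongs to $\cB_Q:=\cB((M+1)Q,Q^\xi\delta)$.

If $x\in E(A,\tau)$, then $\|q(x,\tilde xA)\|<q^{\xi/2-\tau}$ for infinitely many $q$. Let $v$ be an integer vector nearest to $q\tilde x$. Then
\begin{equation}\label{eq:transfer}
\|vA\|\le\|q\tilde xA\|+|(q\tilde x-v)A|\ll q^{\xi/2-\tau}.
\end{equation}
Hence $E(A,\tau)\cap[-M,M]^d\subset\limsup_QF_Q$. To prove that $\hdim E(A,\tau)\le s$, it is therefore enough to find, for each $M$, a value of $\xi$ such that
\begin{equation}\label{eq:series}
\sum_Q\cH^s_\infty(F_Q)<\infty.
\end{equation}
We use two covers of $F_Q$.

\subsection{Cover of $F_Q$ by clusters}

Let $\delta\le R\le Q$, and let $Z$ be a maximal subset of $\cB_Q$ whose points are at mutual distances greater than $2R$. The sets $z+\cB(R,\delta)$ with $z\in Z$ are disjoint subsets of $\cB((M+2)Q,2Q^\xi\delta)$. By Lemma \ref{l:cover},
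\[
\#Z\ll Q^{m\xi}\frac{N(Q,\delta)}{N(R,\delta)}.
\]
Every point of $\cB_Q$ is within $2R$ of a point of $Z$. Suppose that $x$ and $x'$ satisfy \eqref{eq:witness} with vectors $v$ and $v'$ that are within $2R$ of the same point. Then $|q\tilde x-q'\tilde x'|\le6Q^\xi R$. The first coordinate gives $|q-q'|\le6Q^\xi R$, and the others then give $|x-x'|\ll Q^\xi R/Q$. Consequently, for $0<s\le d$,
\begin{equation}\label{eq:cluster}
\cH^s_\infty(F_Q)\ll Q^{n\xi}\,\frac{N(Q,\delta)}{N(R,\delta)}\Big(\frac RQ\Big)^s.
\end{equation}

\subsection{Cover of $F_Q$ when $Q\notin\cQ(\eps)$}

Let $\eta$ be as in Lemma \ref{l:full} (2), and assume that $\xi\le\eta/2$. If $Q\notin\cQ(\eps)$, then $Q$ is not $\eta$-full. By Lemma \ref{l:full} (3), there is $a=(a_0,\dots,a_d)$ with $|a|=1$ such that $|a\cdot v|\ll Q^{1-\eta/2}$ on $\cB_Q$. By \eqref{eq:witness},
\[
|a\cdot\tilde x|\ll Q^{-\eta/2}\quad\text{for all }x\in F_Q.
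\]
If $F_Q$ is non-empty, this forces $\max_{i\ge1}|a_i|\ge1/(2dM)$. So $F_Q$ lies within distance $O(Q^{-\eta/2})$ of an affine hyperplane of $\R^d$. It is thus covered by $O(Q^{(d-1)\eta/2})$ balls of radius $Q^{-\eta/2}$, and
\begin{equation}\label{eq:slab}
\cH^s_\infty(F_Q)\ll Q^{-(s-d+1)\eta/2}.
\end{equation}

\subsection{Completing the proof of the upper bound}

First take $R=\delta$ in \eqref{eq:cluster}. If $\nu/(1+\tau)<s\le d$ and $\xi$ is small, then \eqref{eq:series} holds. Hence
\begin{equation}\label{eq:natural}
\hdim E(A,\tau)\le\min\Big\{d,\frac\nu{1+\tau}\Big\}.
\end{equation}

Next suppose that $\max\{s^*,d-1\}<s'<s\le d$. Choose $\eps$ such that $s_Q(\eps)<s'$ for all large $Q$. If $Q\in\cQ(\eps)$, there is $R\in[\delta,Q^{1-\eps}]$ with $N(Q,\delta)/N(R,\delta)\le(Q/R)^{s'}$, and \eqref{eq:cluster} gives
\[
\cH^s_\infty(F_Q)\ll Q^{n\xi-\eps(s-s')}.
\]
If $Q\notin\cQ(\eps)$, we use \eqref{eq:slab}. Again \eqref{eq:series} holds for small $\xi$. Therefore
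\begin{equation}\label{eq:refined}
\hdim E(A,\tau)\le\max\big\{\min\{d,s^*\},d-1\big\}.
\end{equation}

If $\nu>d$, then Lemma \ref{l:nu} and \eqref{eq:natural} give $\hdim E(A,\tau)\le\min\{d,s^*\}$. If $\nu\le d$, then \eqref{eq:natural} gives $\hdim E(A,\tau)\le d/(1+\tau)$, so $d-1$ can be replaced by $\Delta$ in \eqref{eq:refined}. This proves the upper bound in Theorem \ref{t:main}.

\section{Lower bound of $\hdim E(A,\tau)$}\label{s:lower}

We may assume that $s^*>0$. Fix $s$ with $0<s<\min\{d,s^*\}$. We shall construct a dense subgroup of $\R^D$ of dimension at least $s$ whose directions give points of $E(A,\tau)$.

By the definition of $s^*$ and Lemma \ref{l:full} (1), for each $\eps\in(0,1)$ there are arbitrarily large $\eps$-full numbers $Q$ such that, with $\delta=Q^{-\tau}$,
\begin{equation}\label{eq:frostman}
N(R,\delta)\le(R/Q)^sN(Q,\delta)\quad\text{for all }R\in[\delta,Q^{1-\eps}].
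\end{equation}
We call such a pair $(\eps,Q)$ {\it admissible}.

\subsection{A measure at a single scale}

The Bohr set need not be spread evenly over the ball of radius $Q$. Fullness lets us repeat it periodically, at a small cost in the quality of approximation.

\begin{lem}\label{l:single}
Let $(\eps,Q)$ be admissible, and put
\[
H:=Q^{1+(2D+1)\eps},\qquad\rho:=Q^{(3D+1)\eps-\tau}.
\]
There is a continuous function $f:\R^D\to[0,\infty)$ with the following properties, where $C\ge1$ depends only on $d$ and $m$.
\begin{enumerate}[\upshape(1)]
\item The function $f$ is periodic, with mean value $1$, under a lattice that has a fundamental parallelepiped of diameter at most $DQ^{-\eps}$.
\item For all $z\in\R^D$ and $r>0$, we have $\int_{B(z,r)}f\le C(r^D+Q^{-\eps}r^s)$.
\item If $f(z)>0$, then there is $v\in\Z^D$ with $|Hz-v|\le\rho$ and $\|vA\|\le C(1+|z|)\rho$.
\end{enumerate}
\end{lem}

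\begin{proof}
Let $v_0,\dots,v_d$ be as in the definition of $\eps$-fullness, and let $\Lambda$ be the lattice they generate. They span a parallelepiped of diameter at most $DQ^{1+\eps}$. Take a continuous probability density $\psi$ supported in $B(0,\delta)$ with $\psi\ll\delta^{-D}$. Define
\[
g(y):=\frac1{N(Q,\delta)}\sum_{u\in\cB(Q,\delta)}\psi(y-u),\qquad f(z):=\det\Lambda\sum_{w\in\Lambda}g(Hz-w).
\]
Then $g$ is a probability density supported in $B(0,2Q)$, and (1) holds for the lattice $H^{-1}\Lambda$.

To prove (2), we first show that
\begin{equation}\label{eq:g}
\int_{B(y,R)}g\ll Q^{D\eps}(R/Q)^s\quad\text{for all }y\in\R^D,\ R>0.
\end{equation}

\noindent\textbf{Case 1}: $R>Q^{1-\eps}$. The integral is at most $1$, and $1\le Q^{s\eps}(R/Q)^s$.

\noindent\textbf{Case 2}: $\delta\le R\le Q^{1-\eps}$. Only the vectors $u$ with $|u-y|\le2R$ contribute. There are $O(N(R,\delta))$ of them by Lemma \ref{l:cover}, so \eqref{eq:frostman} applies.

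\noindent\textbf{Case 3}: $R<\delta$. By Lemma \ref{l:cover} and \eqref{eq:frostman} at the radius $\delta$, we have $g\ll\delta^{-D}(\delta/Q)^s$. The integral is therefore $\ll(R/\delta)^D(\delta/Q)^s\le(R/Q)^s$.

This proves \eqref{eq:g}. Now put $R=Hr$. The number of $w\in\Lambda$ with $|w-Hz|\le R+2Q$ is $\ll\max\{R,Q^{1+\eps}\}^D/\det\Lambda$. If $R\ge Q^{1+\eps}$, this gives $\int_{B(z,r)}f\ll H^{-D}R^D=r^D$. Otherwise \eqref{eq:g} and $D-s\ge1$ give
\[
\int_{B(z,r)}f\ll H^{-D}Q^{D+2D\eps}(Hr/Q)^s=Q^{2D\eps}(Q/H)^{D-s}r^s\le Q^{-\eps}r^s.
\]

Finally, if $f(z)>0$, then $|Hz-w-u|\le\delta\le\rho$ for some $w=\sum c_iv_i\in\Lambda$ and $u\in\cB(Q,\delta)$. We have $|w|\le2H(1+|z|)$, so Lemma \ref{l:linalg} (2) yields $|c|\ll(1+|z|)Q^{3D\eps}$. Hence $v=w+u$ satisfies
\[
\|vA\|\le D|c|Q^{\eps-\tau}+\delta\ll(1+|z|)\rho.\qedhere
\]
\end{proof}

\subsection{A subgroup with well approximable directions}

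\begin{prop}\label{p:group}
There is a dense $\sigma$-compact subgroup $G$ of $\R^D$ with $\hdim G\ge s$ such that $z'/z_0\in E(A,\tau)$ whenever $(z_0,z')\in G$ and $z_0>0$.
\end{prop}

\begin{proof}
Put $\eps_j=1/(j+1)$. We will choose admissible pairs $(\eps_j,Q_j)$, $j\ge1$, with $Q_j\to\infty$. Let $H_j$, $\rho_j$ and $f_j$ be given by Lemma \ref{l:single}. For $K\in\N$, define
\[
G_{j,K}:=\{z\in\R^D:|H_jz-v|\le K\rho_j\text{ and }\|vA\|\le K\rho_j\text{ for some }v\in\Z^D\},
\]
and let
\[
G:=\bigcup_{K\ge1}\bigcap_{j\ge1}G_{j,K}.
\]
Each $G_{j,K}$ is closed and symmetric, and $G_{j,K}+G_{j,K'}\subset G_{j,K+K'}$. So $G$ is a $\sigma$-compact subgroup.

Let $z=(z_0,z')\in G$ with $z_0>0$, and put $x=z'/z_0$. Let $v_j$ be the vectors in the definition of $G$, and let $q_j$ be the first coordinate of $v_j$. Then $q_j=H_jz_0+O(\rho_j)$, so $|q_j\tilde x-v_j|\ll\rho_j$. Hence $\|q_j(x,\tilde xA)\|\ll\rho_j$. Since $\eps_j\to0$, we have $\rho_j=H_j^{-\tau+o(1)}=q_j^{-\tau+o(1)}$. Thus $x\in E(A,\tau)$.

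\smallskip
\noindent\textbf{Choice of the scales.} Let $g_0$ be a continuous probability density supported in $B(0,1)$. Put $g_j=f_jg_{j-1}$, and let $\mu_j$ be the measure with density $g_j$. There is $C_0\ge1$ with $\mu_0(B(z,r))\le C_0r^s$ for all balls.

Suppose that $Q_1,\dots,Q_{j-1}$ have been chosen. Then
\begin{equation}\label{eq:weak}
\sup_B|\mu_j(B)-\mu_{j-1}(B)|\to0\quad\text{as }Q_j\to\infty,
\end{equation}
where $B$ runs over all balls. To see this, tile $\R^D$ by period cells of $f_j$ as in Lemma \ref{l:single} (1). The cells contained in $B$ contribute $o(1)$, because $f_j$ has mean $1$ on each cell and $g_{j-1}$ is uniformly continuous with compact support. The cells meeting both $B(0,1)$ and the boundary of $B$ have total volume $O(Q_j^{-\eps_j})$, so they also contribute $o(1)$.

Let $M_j=\sup g_{j-1}$, and take $r_j\in(0,1)$ with $CM_jr_j^{D-s}\le1/2$. Choose $Q_j$ so large that $CM_jQ_j^{-\eps_j}\le1/2$, that the supremum in \eqref{eq:weak} is at most $2^{-j-1}r_j^s$, and that
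\begin{equation}\label{eq:sparse}
DQ_j^{-\eps_j}\le2^{-j}\min\{1,\rho_1/H_1,\dots,\rho_{j-1}/H_{j-1}\}.
\end{equation}

\smallskip
\noindent\textbf{Dimension of $G$.} If $r\le r_j$, then $\mu_j(B(z,r))\le r^s$ by Lemma \ref{l:single} (2). If $r>r_j$, then $\mu_j(B(z,r))\le\mu_{j-1}(B(z,r))+2^{-j-1}r^s$. By induction, for all $j$ and all balls,
\[
\mu_j(B(z,r))\le(C_0+1)r^s.
\]
Also $1/2\le\mu_j(\R^D)\le3/2$. Let $\mu$ be a weak limit of a subsequence of $(\mu_j)$. It is non-zero and satisfies the same bound on balls. By Lemma \ref{l:single} (3), the measures $\mu_i$ with $i\ge j$ are supported on the closed set $G_{j,\lceil2C\rceil}$. Hence the support of $\mu$ lies in $G$, and the mass distribution principle gives $\hdim G\ge s$.

\smallskip
\noindent\textbf{Density of $G$.} Let $J\ge1$ and let $y_{J-1}\in\R^D$ be arbitrary. By Lemma \ref{l:single} (1), we can choose in turn points $y_j$, $j\ge J$, with $f_j(y_j)>0$ and $|y_j-y_{j-1}|\le DQ_j^{-\eps_j}$. By \eqref{eq:sparse}, they converge to a point $y$ with
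\[
|y-y_{J-1}|\le2^{1-J}\qquad\text{and}\qquad|y-y_j|\le\rho_j/H_j\quad(j\ge J).
\]
By Lemma \ref{l:single} (3), there is $K$ such that $y\in G_{j,K}$ for all $j\ge J$. After increasing $K$, the same holds for $j<J$, with $v=0$. So $y\in G$, and $G$ is dense.
\end{proof}

\subsection{Directions of a dense subgroup}

The next proposition can also be deduced from Ren's radial projection theorem in higher dimensions \cite{Ren}. We derive it from the planar theorem by projecting and slicing, a reduction also used in \cite{OSW}. The group structure guarantees that the slices are not collinear.

\begin{prop}\label{p:directions}
Let $G$ be a dense $\sigma$-compact subgroup of $\R^D$, and let $O\subset\R^D$ be a non-empty open set. Then
\[
\hdim\PP(G\cap O)\ge\min\{d,\hdim G\}.
\]
\end{prop}

\begin{proof}
In this proof, norms are Euclidean and balls are open. We may assume that $\hdim G>0$. Fix a non-integer $t$ with $0<t<\min\{d,\hdim G\}$, and put $k=\lceil t\rceil\le d$. Choose a ball $B(z,5\eta)\subset O$ and a compact set $K\subset G$ of diameter less than $\eta$ with $\hdim K>t$.

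By Proposition \ref{p:classical} (1) and (2), there are an orthogonal projection $\pi$ onto a subspace $V$ of dimension $k+1$ and a compact set $K_1\subset\pi(K)$ with $0<\cH^t(K_1)<\infty$. For a linear $2$-plane $\Pi\subset V$, let $P$ be the orthogonal projection of $V$ onto $V\cap\Pi^\perp$. Call $\Pi$ {\it good} if
\[
\hdim(K_1\cap P^{-1}(a))=t-k+1
\]
for a set of $a$ of positive Lebesgue measure. If $k\ge2$, almost every $\Pi$ is good by Proposition \ref{p:classical} (3). If $k=1$, we regard $\Pi=V$ as good. Fix a good plane $\Pi$, and put
\[
\Gamma(c):=\pi(G\cap B(c,2\eta))\cap\Pi\qquad(c\in\R^D).
\]

\smallskip
\noindent\textbf{Claim.} {\it The closure of $\Gamma(c)$ contains $\pi(B(c,\eta))\cap\Pi$.}

For $k=1$ this follows from the density of $G$, so let $k\ge2$. Let $b\in B(c,\eta)$ with $\pi b\in\Pi$, and let $\eta'>0$. Since $P(K_1)$ has positive measure, so does $P(K_2)$ for some compact set $K_2\subset K_1$ of diameter less than $\eta'$. By Steinhaus' theorem, $P(K_2-K_2)$ is a neighbourhood of $0$. As $G$ is dense and $P\pi b=0$, there is $g\in G\cap B(c,\eta)$ with
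\[
|g-b|<\eta'\qquad\text{and}\qquad P\pi g\in P(K_2-K_2).
\]
Choose $g'\in K-K$ with $\pi g'\in K_2-K_2$ and $P\pi g'=P\pi g$. Then $\pi(g-g')$ belongs to $\Gamma(c)$ and is within $2\eta'$ of $\pi b$. The claim follows.

\smallskip
Suppose now that $\Pi$ also meets $\pi(B(z,\eta))$. Translating a suitable slice of $K_1$ by one of its points, we get a compact set $S\subset\pi(K-K)\cap\Pi$ of dimension $t-k+1$. By the claim, there are three non-collinear points $x_1,x_2,x_3\in\Gamma(0)$ and a point $y\in\Gamma(z)$. Put
\[
X=S\cup\{x_1,x_2,x_3\},\qquad Y=y+S.
\]
Then $Y-X\subset\pi(G\cap B(z,5\eta))\cap\Pi$. Writing $Z=\PP(\pi(G\cap O))$, we deduce from Theorem \ref{t:OSW} that
\begin{equation}\label{eq:slice}
\hdim(Z\cap\PP(\Pi))\ge t-k+1.
\end{equation}

If $k=1$, this says that $\hdim Z\ge t$. If $k\ge2$, then \eqref{eq:slice} holds for almost every $\Pi$ in a non-empty open set of planes. In an affine chart $\R^k$ of $\PP(V)$, it therefore holds for almost every line in a non-empty open set of affine lines. By Fubini's theorem, it holds for a family of parallel lines of positive measure. Proposition \ref{p:classical} (4) again gives $\hdim Z\ge t$.

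Finally, $Z$ is the image of $\PP(G\cap O)\setminus\PP(\ker\pi)$ under the locally Lipschitz map induced by $\pi$. Hence $\hdim\PP(G\cap O)\ge t$, and we let $t$ increase to $\min\{d,\hdim G\}$.
\end{proof}

\begin{proof}[Completing the proofs of Theorems \ref{t:main} and \ref{t:count}]
Let $G$ be given by Proposition \ref{p:group}, and let $O=\{(z_0,z'):z_0>0,\ z'/z_0\in U\}$. The chart $\R(z_0,z')\mapsto z'/z_0$ preserves dimension and maps $\PP(G\cap O)$ into $E(A,\tau)\cap U$. By Proposition \ref{p:directions}, $\hdim(E(A,\tau)\cap U)\ge s$. Letting $s$ increase to $\min\{d,s^*\}$ finishes the proof of Theorem \ref{t:main}.

If $\nu>d$, then $s^*=\nu/(1+\tau)$ by Lemma \ref{l:nu}, so the lower bound matches \eqref{eq:natural}. Moreover $\nu\ge d+1-m\tau$ by Lemma \ref{l:cover}, and this exceeds $d$ when $\tau<1/m$. Theorem \ref{t:count} follows.
\end{proof}

\section{Hyperplanes and algebraic subspaces}\label{s:cor}

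\subsection{Proof of Corollary \ref{c:hyper}}

Here $m=1$, $d=n-1$, and $A$ is a column vector with $n$ entries. Put
\[
\nu_0:=\max\Big\{n-\tau,\ n-\frac{1+\tau}{1+\omega}\Big\}.
\]
The assumption on $\tau$ says that $\nu_0>n-1$. By Theorem \ref{t:count}, it suffices to show that $\nu=\nu_0$.

Lemma \ref{l:cover} gives $\nu\ge n-\tau$. Let $0<w<\omega$. There are arbitrarily large $k\in\N$ with $|kA-b|<k^{-w}$ for some integer column $b$. Define $Q$ by $Q^{1+\tau}=k^{1+w}$. If $|v|\le Q/n$ and $k$ divides $vb$, then $\|vA\|\le Qk^{-1-w}=Q^{-\tau}$. By the pigeonhole principle there are $\gg Q^n/k$ such vectors $v\in\Z^n$. So $\nu\ge n-(1+\tau)/(1+w)$, and hence $\nu\ge\nu_0$.

The reverse inequality is trivial if $\omega=\infty$. Otherwise fix $w>\omega$, so that $\|kA\|\gg k^{-w}$ for all $k\in\N$. Put $\delta=Q^{-\tau}$. If $\cB(Q,\delta)$ does not span $\R^n$, then $N(Q,\delta)\ll Q^{n-1}$. Suppose that it does, and let $W$ be the span of the vectors $(v,p)\in\Z^{n+1}$ with $|v|\le Q$ and $|vA-p|\le\delta$.

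\noindent\textbf{Case 1}: $\dim W=n+1$. Then $N(Q,\delta)\ll Q^{n-\tau}$ by Lemma \ref{l:minima}.

\noindent\textbf{Case 2}: $\dim W=n$. Then $W$ has an equation $vb=kp$ with coprime integer coefficients and $k\ge1$. So $\cB(Q,\delta)$ lies in the lattice $\{v\in\Z^n:k\mid vb\}$, which has determinant $k$, and in the convex body
\[
\{v\in\R^n:|v|\le Q,\ |v(kA-b)|\le k\delta\}.
\]
The volume of this body is $\ll Q^{n-1}\min\{Q,k^{1+w}\delta\}$. By Lemma \ref{l:minima},
\[
N(Q,\delta)\ll Q^n\min\{k^{-1},k^wQ^{-1-\tau}\}\le Q^{n-(1+\tau)/(1+w)}.
\]

Letting $w$ decrease to $\omega$, we obtain $\nu\le\max\{n-1,\nu_0\}=\nu_0$. \qed

\subsection{Proof of Corollary \ref{c:alg}}

For $u=(v,p)\in\R^D\times\R^m$, put
\[
|u|_Q:=\max\{Q^{-1}|v|,\ Q^\tau|vA-p|\}.
\]
We use the parametric form of Schmidt's subspace theorem, which goes back to Faltings and W\"ustholz \cite{FW}. The statement below is \cite[Theorem 3 and Proposition 1]{BdS}, applied to the linear map $(v,p)\mapsto(v,vA-p)$ and the flow $\operatorname{diag}(e^{-t}I_D,e^{\tau t}I_m)$, with $Q=e^t$. The expansion rate of $V$, in the sense of that paper, is $-\phi(V)$.

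\begin{thm}\label{t:subspace}
Let $A$ have algebraic entries. Consider the least concave function on $[0,n+1]$ whose graph lies above the points $(\dim V,\phi(V))$, with $V$ rational. Each vertex of this graph comes from exactly one rational subspace, and these subspaces form a flag $\{0\}=V_0\subset\dots\subset V_h=\R^{n+1}$. Let $\beta_1>\dots>\beta_h$ be the slopes of the graph. Then, for $1\le l\le h$:
\begin{enumerate}[\upshape(1)]
\item $\lambda_i(Q,Q^{-\tau})=Q^{-\beta_l+o(1)}$ for $\dim V_{l-1}<i\le\dim V_l$;
\item for each $\xi>0$ and all large $Q$, every $u\in\Z^{n+1}$ with $|u|_Q\le Q^{-\beta_l-\xi}$ lies in $V_{l-1}$.
\end{enumerate}
\end{thm}

The rightmost maximum of the graph is a vertex. So $V_\tau$ is well defined, and it is the member of the flag at which the non-negative slopes end. Part (1) and \eqref{eq:minima} give
\begin{equation}\label{eq:algcount}
N(Q,Q^{-\tau})=Q^{\phi(V_\tau)+o(1)},\qquad\text{so that}\qquad\nu=\phi(V_\tau).
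\end{equation}
By part (2), there is $\xi_0>0$ such that, for large $Q$,
\begin{equation}\label{eq:trap}
u\in\Z^{n+1}\text{ and }|u|_Q\le Q^{\xi_0}\quad\Longrightarrow\quad u\in V_\tau.
\end{equation}

Let $x\in E(A,\tau)$. There are arbitrarily large $q$ for which an integer vector $u$ nearest to $q(\tilde x,\tilde xA)$ satisfies $|u|_q\le q^{\xi_0}$. By \eqref{eq:trap}, $(\tilde x,\tilde xA)=\lim u/q$ belongs to $V_\tau$. Thus $(x,\tilde xA)\in\cL_\tau$. Together with \eqref{eq:natural} and \eqref{eq:algcount}, this proves the upper bound. It also settles the cases where $\cL_\tau$ is empty or a point.

Suppose that $\dim\cL_\tau\ge1$. After a permutation of the coordinates, $\cL_\tau$ is parametrized by an algebraic matrix. Replacing $\cL_A$ by $\cL_\tau$ replaces $\widehat\cL_A$ by $\widehat\cL_A\cap V_\tau$. This does not increase $\phi$, and it does not change $\phi(V_\tau)$. So it does not change $V_\tau$, and for the lower bound we may assume that $\widehat\cL_A\subset V_\tau$.

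By part (1) and \eqref{eq:trap}, the space $V_\tau$ has a basis of integer vectors with $|u|_Q\le Q^{o(1)}$. Hence each of its points is within $|\cdot|_Q$-distance $Q^{o(1)}$ of $\Z^{n+1}$. Given $\eta\in(0,1)$, apply this to the points $Q^{1+\eta/2}(e_i,e_iA)$, where $e_0,\dots,e_d$ is the standard basis of $\R^D$. We obtain $v_i\in\Z^D$ with
\[
|v_i-Q^{1+\eta/2}e_i|\le Q^{1+o(1)}\qquad\text{and}\qquad\|v_iA\|\le Q^{-\tau+o(1)}.
\]
So every large $Q$ is $\eta$-full. Lemma \ref{l:nu} (1) gives $s^*=\phi(V_\tau)/(1+\tau)$, and Theorem \ref{t:main} supplies the lower bound. \qed

\section{Sharpness of the threshold}\label{s:sharp}

We prove Theorem \ref{t:sharp} by a random construction. For both matrices, the good approximations at a given scale lie in a rational hyperplane of $\R^D$. This hyperplane is fixed for $A$, whereas for $A'$ it moves with the scale.

Take integers $0=a_1<b_1<c_1<a_2<b_2<c_2<\cdots$ such that $b_1\ge2$ and each term is at least the square of the preceding one. Let $\gamma_j\in\mathrm{GL}_D(\Z)$ be the identity matrix with its last column replaced by $(j^d,\dots,j,1)^{\mathrm T}$. The entries of $\gamma_j^{\pm1}$ have absolute value at most $j^d$.

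Let $X_1,X_2,\dots$ be random $D\times m$ matrices. All their entries are independent and uniform on $\{0,1\}$, except that the first $d$ rows of $X_i$ vanish whenever $b_j<i\le c_j$ for some $j$. Define
\[
A:=\sum_{i\ge1}2^{-i}X_i,\qquad A':=\sum_{j\ge1}\ \sum_{a_j<i\le a_{j+1}}2^{-i}\gamma_jX_i.
\]
Both matrices lie in a fixed bounded set. We show that almost surely they have the required properties.

\subsection{Comparison of the counting functions}

By Lemma \ref{l:cover}, it suffices to prove \eqref{eq:sameN} when $R$ and $1/\delta$ are powers of $2$. Put $t=\log_2(R/\delta)$. Every large $t$ falls into one of the following two cases, and in both of them $\log j=o(t)$.

\smallskip
\noindent\textbf{Case 1}: $\sqrt{a_jb_j}\le t\le a_{j+1}$. Then $a_j=o(t)$. We can write
\[
A'=\gamma_jA+2^{-a_j}Z+F,
\]
where $Z$ is an integer matrix and the entries of $F$ are $O(j^d2^{-t})$. Hence, for some $K=2^{o(t)}$,
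\begin{equation}\label{eq:conj}
v\in\cB_{A'}(R,\delta)\quad\Longrightarrow\quad2^{a_j}v\gamma_j\in\cB_A(KR,K\delta).
\end{equation}
Lemma \ref{l:cover} gives $N_{A'}(R,\delta)\le2^{o(t)}N_A(R,\delta)$. The same argument with $\gamma_j^{-1}$ gives the opposite inequality.

\smallskip
\noindent\textbf{Case 2}: $a_{j+1}<t<\sqrt{a_{j+1}b_{j+1}}$. Then $c_j=o(t)$ and $t<b_{j+1}$. Let $Y$ be either $A$ or $A'$. We claim that $Y$ falls in any given cube of side $2^{-t}$ with probability at most $2^{-Dmt+o(t)}$.

Condition on all $X_i$ with $i\notin(c_j,t]$, and put
\[
Y_1=\sum_{c_j<i\le a_{j+1}}2^{-i}X_i,\qquad Y_2=\sum_{a_{j+1}<i\le t}2^{-i}X_i.
\]
The pair $(Y_1,Y_2)$ takes $2^{Dm(t-c_j)}$ equally likely values. Only $O(1)$ of them place $Y_1+Y_2$ in a given cube of side $2^{-t}$. If $\gamma_jY_1+\gamma_{j+1}Y_2$ lies in such a cube, then the integer matrix $2^{a_{j+1}}\gamma_jY_1$ lies in a cube of side $O(j^d)$. This leaves $j^{O(1)}$ choices for $Y_1$, and then $O(1)$ choices for $Y_2$. The claim follows.

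Let $0<|v|\le R$. On a cube of side $2^{-t}$ that meets $\{Y:\|vY\|\le\delta\}$, we have $\|vY\|\le(D+1)\delta$. The latter condition defines a set of measure $O(\delta^m)$ in our bounded region. So $O(\delta^m2^{Dmt})$ grid cubes of side $2^{-t}$ cover the event $\|vY\|\le\delta$, and its probability is at most $2^{o(t)}\delta^m$.

Thus $N_Y(R,\delta)-1$ has expectation at most $2^{o(t)}R^D\delta^m$. There are $t+1$ pairs $(R,\delta)$ for each $t$. By Markov's inequality, with a factor $t^3$, and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:generic}
N_Y(R,\delta)-1\le2^{o(t)}R^D\delta^m
\end{equation}
for all but finitely many pairs in Case 2. With the lower bound of Lemma \ref{l:cover}, this shows that both counting functions equal $2^{o(t)}\max\{1,R^D\delta^m\}$. Hence \eqref{eq:sameN} holds almost surely.

\subsection{The set $E(A,\tau)$}

The last row of $A$ is uniform on $[0,1]^m$ and independent of the other rows. If $v=(v_0,\dots,v_d)\in\Z^D$ and $v_d\ne0$, then $\|vA\|\le|v|^{-\tau/4}$ has probability $O(|v|^{-m\tau/4})$. These probabilities are summable, since $m\tau>4D$. So almost surely, for all large $|v|$,
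\begin{equation}\label{eq:last}
\|vA\|\le|v|^{-\tau/4}\quad\Longrightarrow\quad v_d=0.
\end{equation}
By \eqref{eq:transfer}, every $x\in E(A,\tau)$ then has $x_d=0$. In other words, $E(A,\tau)=E(A_0,\tau)\times\{0\}$, where $A_0$ consists of the first $d$ rows of $A$.

The entries of $A_0$ are within $2^{-c_j}$ of $2^{-b_j}\Z$. For $Q=2^{\sqrt{b_jc_j}}$ and large $j$, every $v\in2^{b_j}\Z^d$ with $|v|\le Q$ therefore satisfies $\|vA_0\|\le dQ2^{-c_j}\le Q^{-\tau}$. Hence the exponent $\nu$ of $A_0$ equals $d$. Theorem \ref{t:count}, applied in dimension $d-1$, gives $\hdim E(A,\tau)=\Delta$.

\subsection{The sets $E(\gamma A',\tau)$}

Suppose that $x\in E(\gamma A',\tau)$, and put $z=\tilde x\gamma\ne0$. By \eqref{eq:transfer} for the matrix $\gamma A'$, there are arbitrarily large $q$ and vectors $v\in\Z^D$ with
\[
|v-qz|=O(1)\qquad\text{and}\qquad\|vA'\|\le|v|^{-3\tau/4}.
\]
Choose $R$ and $\delta$, both integer powers of $2$, with $R/2<|v|\le R$ and $R^{-\tau/2}\le\delta<2R^{-\tau/2}$. For large $q$, the vector $v$ is a non-zero element of $\cB_{A'}(R,\delta)$. Also $t\asymp\log R$ and $R^D\delta^m\ll R^{-D}$, so \eqref{eq:generic} rules out Case 2.

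We are thus in Case 1, with $j\to\infty$ as $q\to\infty$. By \eqref{eq:conj}, the vector $w=2^{a_j}v\gamma_j$ satisfies
\[
2^{a_j}\le|w|\le R^{1+o(1)}\qquad\text{and}\qquad\|wA\|\le R^{-\tau/2+o(1)}.
\]
Now \eqref{eq:last} gives $w_d=0$, that is, $\sum_{i=0}^dv_ij^{d-i}=0$. Therefore
\[
\Big|\sum_{i=0}^dz_ij^{d-i}\Big|\ll\frac{j^d}q\longrightarrow0.
\]
A non-zero polynomial cannot tend to $0$ along a sequence $j\to\infty$. This contradiction shows that $E(\gamma A',\tau)$ is empty, and completes the proof of Theorem \ref{t:sharp}. \qed

\begin{thebibliography}{99}

\bibitem{BS} D. Badziahin and N. Shulga, \emph{Simultaneous Diophantine approximation on the three-dimensional Veronese curve: the complete Hausdorff dimension story}, arXiv:2608.25335.

\bibitem{BDV} V. Beresnevich, D. Dickinson and S. Velani, \emph{Diophantine approximation on planar curves and the distribution of rational points}, Ann. of Math. (2) \textbf{166} (2007), 367--426.

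\bibitem{BLVV} V. Beresnevich, L. Lee, R. C. Vaughan and S. Velani, \emph{Diophantine approximation on manifolds and lower bounds for Hausdorff dimension}, Mathematika \textbf{63} (2017), 762--779.

\bibitem{BY} V. Beresnevich and L. Yang, \emph{Khintchine's theorem and Diophantine approximation on manifolds}, Acta Math. \textbf{231} (2023), 1--30.

\bibitem{BF} I. Borosh and A. S. Fraenkel, \emph{A generalization of Jarn\'ik's theorem on Diophantine approximations}, Nederl. Akad. Wetensch. Proc. Ser. A \textbf{75} (1972), 193--201.

\bibitem{BdS} E. Breuillard and N. de Saxc\'e, \emph{A subspace theorem for manifolds}, J. Eur. Math. Soc. \textbf{26} (2024); numbering as in arXiv:2101.04055.

\bibitem{EV} P. Erd\H os and B. Volkmann, \emph{Additive Gruppen mit vorgegebener Hausdorffscher Dimension}, J. Reine Angew. Math. \textbf{221} (1966), 203--208.

\bibitem{Fa} K. J. Falconer, \emph{Sets with large intersection properties}, J. London Math. Soc. (2) \textbf{49} (1994), 267--280.

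\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.

\bibitem{He} Y. He, \emph{A unified approach to mass transference principle and large intersection property}, Adv. Math. (2025).

\bibitem{Henk} M. Henk, \emph{Successive minima and lattice points}, Rend. Circ. Mat. Palermo (2) Suppl. \textbf{70} (2002), 377--384.

\bibitem{Hu} J.-J. Huang, \emph{Extremal affine subspaces and Khintchine--Jarn\'ik type theorems}, Geom. Funct. Anal. \textbf{34} (2024), 113--163; numbering as in arXiv:2208.04255.

\bibitem{HL} J.-J. Huang and J. J. Liu, \emph{Simultaneous approximation on affine subspaces}, Int. Math. Res. Not. IMRN (2021); arXiv:1811.06531.

\bibitem{KM} R. Kaufman and P. Mattila, \emph{Hausdorff dimension and exceptional sets of linear transformations}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{1} (1975), 387--392.

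\bibitem{Kl} D. Kleinbock, \emph{Extremal subspaces and their submanifolds}, Geom. Funct. Anal. \textbf{13} (2003), 437--466.

\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{OSW} T. Orponen, P. Shmerkin and H. Wang, \emph{Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem}, Geom. Funct. Anal. \textbf{34} (2024), 164--201.

\bibitem{PR} T. Persson and H. W. J. Reeve, \emph{A Frostman-type lemma for sets with large intersections, and an application to Diophantine approximation}, Proc. Edinb. Math. Soc. (2) \textbf{58} (2015), 521--542.

\bibitem{Ren} K. Ren, \emph{Discretized radial projections in $\R^d$}, arXiv:2309.04097.

\bibitem{Zh} Y. Zhang, \emph{Diophantine exponents of affine subspaces: the simultaneous approximation case}, J. Number Theory \textbf{129} (2009), 1976--1989.

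\end{thebibliography}

\end{document}
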